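# Luttinger's Theorem for Dilute Fermions with Arbitrary Repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luttinger's theorem is proved, up to an error smaller than every power of the density, for the true ground states of dilute lattice fermions in three or more dimensions. The repulsion has finite range and arbitrary strength, so the Hubbard model at $U=\infty$ is included. The bounds are uniform in the coupling and the volume, and no Fermi liquid hypothesis is made. The large Fermi surface of the infinitely coupled Kondo lattice near half filling follows.

---

The Fermi surface of a metal is located by the sudden fall of the occupation number in momentum space. Luttinger [1] argued, order by order in the interaction, that the volume it encloses is determined by the density alone. His theorem is applied routinely to strongly correlated electrons, where that expansion is unavailable and where its validity is still debated [2].

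Oshikawa [3] gave an argument at any coupling, assuming that the system is a Fermi liquid. Praz, Feldman, Knörrer and Trubowitz [4] combined the integrality of the particle number with the renormalization of [5]. They obtained the theorem as an identity of formal power series in the coupling. Convergent constructions are known in two dimensions at weak coupling, for asymmetric Fermi curves [6] and at positive temperature [7].

Much less is known about ground states at strong coupling. The energy of the dilute Hubbard model is known through the first interaction term [8]. Lapa [9] bounded its occupation numbers outside an energy layer of width $U\sqrt\rho$, which in three dimensions exceeds the Fermi energy at low density. Recently, Benedikter, Giacomelli, Lauritsen and Lill [10] computed the occupation numbers of a trial state of the dilute gas, averaged over momenta $\rho^{1/3+\alpha}$ with $\alpha<1/27$.

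Here we prove that every ground state of the dilute gas has a Fermi surface that is sharp to all orders in the density, and that its volume obeys Luttinger's theorem to the same accuracy. The bare repulsion is never expanded and may be infinite.

As in [4], the density is fixed by particle number conservation. We construct a number-conserving unitary that takes the ground state very close to a free Fermi sea. A strong repulsion is not a small perturbation of the Hamiltonian. It is, however, a small perturbation of $e^{-\tau H}$ for large $\tau$, because random walks in three dimensions rarely meet. A normal form for this semigroup produces a weak interaction between slow particles. A second normal form removes the weak interaction, scale by scale, near the Fermi surface.

Several ideas are borrowed. The random walk expansion is Ginibre's [11]. The normal forms are of the Schrieffer–Wolff and Głazek–Wilson type [12], with smooth energy filters as in [13]. Lucas [14] has recently used such transformations, for weak interactions, to show that fast dressed fermions are rare at low density. Our Lemma 1 is a fermionic relative of the graph bounds of [15], and Lemma 2 was suggested by trace estimates and matrix paving [16].

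We consider spin-$\frac12$ fermions on the periodic lattice $\mathbb Z_L^d$, $d\ge3$, with
$$H_\lambda=H_0+\lambda V,\qquad H_0=\sum_{k,\sigma}\varepsilon(k)a^*_{k\sigma}a_{k\sigma},\qquad V=\sum_{i<j}v(x_i-x_j).\tag{1}$$
Here $\varepsilon(k)=\sum_j(2-2\cos k_j)$, and $v\ge0$ is even and finitely supported. The Hubbard model is $v(x)=\delta_{x,0}$. We allow $0<\lambda\le\infty$, where $H_\infty$ is $H_0$ compressed to the configurations with $V=0$.

Let $N$ be the number operator and $0<\mu\le3$. A ground state is any state supported on the lowest eigenspace of $H_\lambda-\mu N$, whose eigenvalue we call $\mathcal E_\lambda$. We write $n_\sigma(k)=\langle a^*_{k\sigma}a_{k\sigma}\rangle$ and $\rho=\langle N\rangle/L^d$. The Brillouin zone has volume one. The small parameter is
$$g=\min(\lambda,1)\sqrt\mu .\tag{2}$$
It is small at low density whatever $\lambda$ is. It is also small at fixed $\mu$ when $\lambda$ is small.

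**Theorem 1:** *For every integer $M\ge1$ there are $g_M,C_M>0$, depending only on $M,d,v$, with the following property. If $g\le g_M$ and $L\ge g^{-C_M}$, there is a smooth real function $E$ on the Brillouin zone with*
$$|E-\varepsilon+\mu|\le g^{1/150}\mu,\qquad|\nabla(E-\varepsilon)|\le g^{1/150}\sqrt\mu,$$
*such that every ground state satisfies*
$$\big|n_\sigma(k)-\mathbf 1(E(k)<0)\big|\le g^{1/60}\tag{3}$$
*for all but at most $g^ML^d$ pairs $(k,\sigma)$, and*
$$\big|\rho-2\,\mathrm{Vol}\{E<0\}\big|\le g^M.\tag{4}$$

Theorem 1 will follow from Theorem 2, on weak interactions, and Theorem 3, which reduces a strong repulsion to a weak one.

We first fix some conventions. If $\lambda\ge\mu$ (the dilute case), put $p=\mu^{1/200}$. If $\lambda<\mu$ (the weak case), put $p=\lambda^{1/5}$. For $g<1$ we have in both cases
$$p^{300}\le g\le2p^5,\qquad\mu\ge p^{200}.$$
Set $\kappa=\sqrt\mu$, $D=700M$ and $b=1/(2D)$. Throughout, $p$ is small and $L$ exceeds a sufficiently large power of $1/p$.

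Constants never depend on $\lambda,\mu,L$. We write $A\lesssim B$ for $A\le CB$, and $A\prec B$ if $A\le C_\epsilon p^{-\epsilon}B$ for every $\epsilon>0$. A quantity is *negligible* if it is $O(p^j)$ for every $j$. We fix smooth even functions $\chi,\varphi$ with values in $[0,1]$. The function $\chi$ equals one on $[-1,1]$ and vanishes outside $[-2,2]$, and $\varphi(x)=\chi(4x)$.

Normal-ordered operators are described by kernels $K(z_1,\dots,z_m)$, with $m$ even and $z=(x,\sigma)$. The arguments are called legs. A kernel has *range* $r$ if, for some $C$ and every $j$,
$$|K|\le C_j\,p^{-C}\big(1+\mathrm{diam}(x_1,\dots,x_m)/r\big)^{-j}.$$
Its part with diameter above $p^{-\epsilon}r$ is then negligible. A Fourier multiplier with $|\partial^\alpha f|\prec r^{|\alpha|}$ has range $r$. A connected contraction of boundedly many kernels of range $r$ has range $r$.

To measure size we use *networks*. A network is a finite connected multigraph with external legs, in which every vertex has even degree. Each vertex carries one summation index from a finite set. Each line, and each leg, carries a matrix of operator norm at most one between the indices at its ends. Summing over the vertex indices gives a kernel. Define
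$$\|K\|_*=\inf\sum_j|c_j|\,2^{\,\text{number of independent cycles of }K_j},$$
where the infimum is over all decompositions $K=\sum c_jK_j$ into networks.

Three properties are immediate:

- A matrix applied to one leg costs at most its operator norm.
- Contracting two legs of a kernel through a matrix costs at most twice its norm.
- Joining two kernels by $j\ge1$ lines gives norm at most $2^{j-1}\|K\|_*\|K'\|_*$.

One-vertex networks with translations on the legs also show that
$$\|K\|_*\lesssim\sum_{y_2,\dots,y_m}\ \max_{x,\,\text{spins}}|K(x,x+y_2,\dots,x+y_m)|.\tag{5}$$
For a finite sum of kernels we add the norms.

**Lemma 1:** *Attach to each leg of $K$ a creation or annihilation operator of a canonical fermion system $c$, with all creators on the left, and call the result $K(c)$. Then*
$$\|[K(c),c(f)]\|\lesssim\|K\|_*\|f\|.\tag{6}$$
*Suppose the first leg is a creator, the last is an annihilator, and both are supported in a set of modes with number operator $N'$. Then*
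$$|\langle\phi,K(c)\psi\rangle|\lesssim\|K\|_*\,\|N'^{1/2}\phi\|\,\|N'^{1/2}\psi\|.\tag{7}$$
*The constants depend only on $m$. For $m=2$, the matrix $K$ has norm at most $\|K\|_*$.*

<u>Proof:</u> In (6), one leg is contracted with $f$. In (7), we move the outer two operators onto $\phi$ and $\psi$, so that two legs become the indices of an operator-valued matrix. Call these one or two legs marked.

The other $l$ legs carry a normal-ordered product. Let $J$ be the second quantization of the isometry $f\mapsto l^{-1/2}(f,\dots,f)$. The product equals $l^{l/2}J^*(\cdots)J$, where the factors inside belong to $l$ different anticommuting copies of the system. Up to a fixed unitary, this is a tensor product. A particle–hole transformation in one tensor factor turns creators into annihilators. We may thus assume that each unmarked leg is *fermionic*, meaning that it carries annihilators $a_i$ on its own tensor factor.

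For operators $B_i$ on the remaining factors, put $\nu(B)=\|\sum_ia_i\otimes B_i\|$. We need three facts.

(a) If $\|A\|\le1$, then $\nu(AB)\le\nu(B)$. Indeed, $A$ is a corner of a unitary, unitaries are implemented on Fock space, and discarding modes is a compression.

(b) For odd $j$, $\|\sum_ia_i^{\otimes j}\otimes B_i\|\le\nu(B)$. For different $i$, the operators $a_i^{\otimes j}$ anticommute with each other and with each other's adjoints. They square to zero, and $P_i=\{a_i^{\otimes j},a_i^{*\otimes j}\}$ is a projection commuting with all of them and their adjoints. On a joint eigenspace of the $P_i$, some of them vanish and the rest are canonical.

(c) $\|\sum_iB_{ii}\|\le2\|\sum_{i,j}a_i\otimes a_j\otimes B_{ij}\|$. In a real representation, the maximally entangled vector gives $\langle a_i\otimes a_j\rangle=\delta_{ij}/2$.

Take a network and a spanning tree. By (c), each line outside the tree may be cut into two fermionic legs, at the cost of a factor 2. A leaf of the tree without marked legs now has an odd number of fermionic legs. By (a) and (b), we may replace it by one fermionic leg on its neighbour. We repeat this as long as possible.

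With one marked leg, a single vertex remains, and (a) and (b) bound it by $\|f\|$. With two marked legs, a path remains. After we remove the matrices on its fermionic legs by (a), it is a product of contractions. These are the line matrices and the diagonal operators $\bigoplus_ia_i^{\otimes j}$. ∎

In particular, a number-conserving normal-ordered operator has norm $\lesssim\|K\|_*L^d$.

We next show that $\|K\|_*$ decreases when the legs are confined to low energy. For $\Lambda\lesssim1$ put $r(\Lambda)=\sqrt{\Lambda+\mu}/\Lambda$. Call $E$ *admissible* at scale $\Lambda$ if
$$|E-\varepsilon+\mu|\prec p^3\mu,\qquad|\partial^\alpha(E-\varepsilon)|\prec p^3\kappa\,r(\Lambda)^{|\alpha|-1}\quad(|\alpha|\ge1).\tag{8}$$
Since $|\nabla\varepsilon|^2\le4\varepsilon$, the chain rule then gives $|\partial^\alpha F(E/\Lambda)|\prec r(\Lambda)^{|\alpha|}$ for every fixed smooth $F$ whose derivative has compact support.

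**Lemma 2:** *Up to negligible terms, the following bounds hold.*

*(i) Let $K$ have range $r'\le r$. Multiply $j\ge2$ of its legs by a function $f(k)$ supported in $|k|\lesssim1/r$, with $|\partial^\alpha f|\prec r^{|\alpha|}$. The result has norm $\prec(r'/r)^{d(j-2)/2}\|K\|_*$.*

*(ii) Let $K$ have range $r(\Lambda')$, and let $E$ be admissible at a scale $\Lambda\le\Lambda'$. Multiply four legs by $\chi(E/\Lambda)$. The result has norm $\prec(\Lambda/\Lambda')\|K\|_*$.*

<u>Proof:</u> Let $y(x)\in\mathbb Z_L^{d'}$ be either $x$ itself, or $u\cdot x$ for a fixed integer vector $u$. Let $P_y$ project on the sites with $y(x)=y$. Suppose that each of the $j$ multipliers obeys
$$\|P_y|f|^2P_{y'}\|\prec r^{-d'}(1+|y-y'|/r)^{-d'-1}.\tag{9}$$

Put $r''=p^{-\epsilon}r'$; we may assume $r''\le r$. Divide $\mathbb Z_L^{d'}$ into cubes of side comparable to $r''$. Colour them with $O((r/r'')^{d'})$ colours so that cubes of equal colour are at distance at least $r$. Let $A_a$ be the set of sites whose image has colour $a$. Let $A_a^+$ be the corresponding set for cubes enlarged by $Cr''$.

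By (5), $K$ differs negligibly from $\sum_aK\,\mathbf 1_{A_a}(x_1)\prod_{i=2}^j\mathbf 1_{A_a^+}(x_i)$. Schur's test and (9) give $\|f\mathbf 1_{A_a^+}\|^2\prec(r''/r)^{d'}$. Summing over the colours, we gain the factor $(r'/r)^{d'(j-2)/2}$. With $y=x$ this proves (i).

If $\Lambda\ge\mu/20$, then (ii) follows from (i). Suppose $\Lambda<\mu/20$. If $\Lambda'>\mu$, we first apply (i) to $\chi(\varepsilon/2\mu)$, which equals one on the support of $\chi(E/\Lambda)$. This gains $\mu/\Lambda'$ and leaves a kernel of range $r(\mu)$. So we may assume $\Lambda'\le\mu$, in which case $r(\Lambda')/r(\Lambda)\asymp\Lambda/\Lambda'$.

On the support of $\chi(E/\Lambda)$ we have $\varepsilon\le3.5$ and $|\nabla E|\asymp\kappa$. Split this support smoothly into boundedly many patches of diameter $c\kappa$, with $c$ small. A nonzero vector is orthogonal to at most $d-1$ of the vectors $u=(1,l,\dots,l^{d-1})$, $0\le l\le4(d-1)$. By compactness, for any four patches one of these vectors satisfies $|u\cdot\nabla E|\gtrsim\kappa$ on all four.

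For a multiplier $f$ localized to one of these patches, the function $t\mapsto|f(k+tu)|^2$ is supported on a set of measure $\lesssim\Lambda/\kappa\asymp1/r(\Lambda)$. Its $l$-th derivative is $\prec r(\Lambda)^l$. Conjugation with $e^{itu\cdot x}$ shifts $k$ by $tu$. Hence the left side of (9) is bounded by the supremum over $k$ of the $L$-periodized Fourier coefficient of this function of order $y-y'$. Thus (9) holds with $d'=1$, and (ii) follows. ∎

We now turn to the normal form near the Fermi surface. Write $h(E)=\sum E(k)a^*_{k\sigma}a_{k\sigma}$, and let
$$H_E=\sum_{E(k)\ge0}E(k)\,a^*_{k\sigma}a_{k\sigma}+\sum_{E(k)<0}|E(k)|\,a_{k\sigma}a^*_{k\sigma}$$
be the excitation energy above the sea $\{E<0\}$.

In momentum space, commutation with $h(E)$ multiplies a kernel by the energy transfer $\omega=\sum_{\rm creators}E-\sum_{\rm annihilators}E$. The kernel has *width* $w$ if it vanishes for $|\omega|>w$. Widths add under contraction.

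Let $\mathcal F_w$ denote multiplication by $\varphi(\omega/w)$, and $\mathcal I_w$ multiplication by $(1-\varphi(\omega/w))/\omega$. Both $\mathcal F_w$ and $w\mathcal I_w$ are integrals of $e^{is\omega/w}$ against a bounded, rapidly decreasing function of $s$. Since $e^{is\omega/w}$ acts by a unitary on each leg, they are bounded for $\|\cdot\|_*$.

An *interaction* is a Hermitian sum of boundedly many normal-ordered terms, each with at least four legs and a bounded number of them. It is required to conserve $N$ and to be invariant under translations and spin rotations.

**Theorem 2:** *Let $\mu\le\Lambda_0\lesssim1$. Let $W$ be an interaction of range $r(\Lambda_0)$, of width $b\Lambda_0$ relative to $\varepsilon$, and with $\|W\|_*\prec p^5\Lambda_0$. Then there are a function $E$, admissible at some scale, a real number $e$, and a unitary $U$ commuting with $N$ such that*
$$\tfrac12H_E-p^DL^d\ \le\ U(H_0-\mu N+W)U^*-e\ \le\ 2H_E+p^DL^d.\tag{10}$$
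*Moreover, $\|Ua_{k\sigma}U^*-a_{k\sigma}\|\prec p^3$, and $U$ involves only modes with $\varepsilon(k)\le3\Lambda_0$.*

<u>Proof:</u> Put $\Lambda_s=p^s\Lambda_0$, $E_0=\varepsilon-\mu$ and $W_0=W$. We construct inductively $E_s$, admissible at scale $\Lambda_s$, and an interaction $W_s$ such that
$$W_s\text{ has range }r(\Lambda_s)/p,\qquad W_s\text{ has width }b\Lambda_s\text{ relative to }E_s,\qquad\|W_s\|_*\prec p^4\Lambda_s.\tag{11}$$

*One step.* Write $\chi_s=\chi(E_s/\Lambda_s)$ and $w=b\Lambda_{s+1}$. Define a map $\mathcal C$ as follows: Wick order an operator with respect to the sea $\{E_s<0\}$, and multiply every leg by $\chi_s$. In terms of ordinary normal ordering, $\mathcal C$ contracts any number of creator–annihilator pairs through $(1-\chi_s^2)\mathbf 1(E_s<0)$ and multiplies the remaining legs by $\chi_s$. Both multipliers are smooth functions of $E_s/\Lambda_s$. Hence $\mathcal C$ is bounded and preserves widths and the range in (11).

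On legs carrying $\chi_s$, the factor $e^{itE_s/w}$ has derivatives $\prec((1+|t|)r(\Lambda_s)/p)^{|\alpha|}$. So $\mathcal F_w\mathcal C$ and $\mathcal I_w\mathcal C$ also preserve this range.

Let $S=S_1+\dots+S_D$, and count $W_s$ as first order and $S_j$ as $j$-th order. In the commutator expansion of $e^S(h(E_s)+W_s)e^{-S}$, write the terms of order $j$ as $X_j+[S_j,h(E_s)]$. Then $X_1=W_s$, and $X_j$ depends only on $S_1,\dots,S_{j-1}$. Choose
$$S_j=\mathcal I_w\mathcal CX_j,\qquad\text{so that}\qquad[S_j,h(E_s)]=-(1-\mathcal F_w)\mathcal CX_j .$$

The operator $S_j$ is anti-Hermitian. It has no constant or quadratic part, since these have $\omega=0$. Therefore each $X_j$ is an interaction. By induction on $j$,
$$\|S_j\|_*\prec p^{3j},\qquad\|X_j\|_*\prec p^{3j+1}\Lambda_s,$$
and $X_j$ has width $jb\Lambda_s\le\Lambda_s/2$. With $X=\sum_{j\le D}X_j$, Taylor's formula and Lemma 1 give
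$$e^S(h(E_s)+W_s)e^{-S}=h(E_s)+\mathcal F_w\mathcal CX+R_s+O(p^{3D}L^d),\qquad R_s=(1-\mathcal C)X.\tag{12}$$

By symmetry, $\mathcal F_w\mathcal CX=\text{const}+h(\Sigma_s)+W_{s+1}$, with $\Sigma_s$ a real function and $W_{s+1}$ an interaction. We put $E_{s+1}=E_s+\Sigma_s$.

As long as $\Lambda_s\ge\mu$, the map $\mathcal C$ makes no contractions and $\Sigma_s=0$. Otherwise, $\Sigma_s$ has range $r(\Lambda_s)/p\asymp r(\Lambda_{s+1})$, and $|\Sigma_s|\prec p^3\Lambda_{s+1}$ on the dual lattice. Extend it to the Brillouin zone by the real part of its Fourier sum over a centred fundamental domain. The size bound persists because $L$ is large.

The range gives $|\partial^\alpha\Sigma_s|\le C_\alpha p^{-C}r(\Lambda_{s+1})^{|\alpha|}$, with $C$ independent of $\alpha$. Interpolating between derivatives of order zero and of arbitrarily high order yields
$$|\partial^\alpha\Sigma_s|\prec p^3\Lambda_{s+1}r(\Lambda_{s+1})^{|\alpha|}.$$
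So $E_{s+1}$ is admissible at scale $\Lambda_{s+1}$. The width of $W_{s+1}$ is $w/2$ relative to $E_s$, and hence at most $w$ relative to $E_{s+1}$.

*The norm of $W_{s+1}$.* Let $\mathcal L_s$ be $\mathcal F_w\mathcal C$ followed by deletion of constant and quadratic terms. Let $Y_s=X-W_s$. Then
$$W_{s+1}=\mathcal L_s\cdots\mathcal L_0W_0+\sum_{t\le s}\mathcal L_s\cdots\mathcal L_tY_t .$$
Each product of maps is a bounded superposition of self-contractions and Fourier multipliers on legs. At least four legs survive, and they carry $\chi_s$. Multipliers commute, so these four cutoffs may be applied first.

By Lemma 2(ii), the first term has norm $\prec p^5\Lambda_s$. The kernel $Y_t$ has norm $\prec p^7\Lambda_t$ and range $r(\Lambda_t)/p\le r(\Lambda_{t+2})$. Its contribution is therefore
$$\prec p^7\Lambda_t\,\Lambda_s/\Lambda_{t+2}=p^5\Lambda_s .$$
This follows from Lemma 2(ii) for $s\ge t+2$ and is trivial otherwise. Since $p^5\Lambda_s=p^4\Lambda_{s+1}$, (11) is reproduced.

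*The terms $R_s$.* Write $R_s$ in normal order with respect to the particles and holes of $E_s$. Its kernels have norm $\prec p^4\Lambda_s$ and contain the factor $1-\prod_i\chi_s(k_i)$. Some leg thus has $|E_s|\ge\Lambda_s$.

Now $\omega$ is the energy of the excitations created minus that of the excitations destroyed, and $|\omega|\le\Lambda_s/2$. So some leg of the opposite type has $|E_s|\ge\Lambda_s/(2m)$, where $m$ bounds the number of legs. Decomposing according to these two legs and using (7), we get
$$\pm R_s\prec p^4\Lambda_sN_s ,$$
where $N_s$ counts the excitations with $|E_s|\ge\Lambda_s/(2m)$.

All later changes of $E_s$ are $\prec p^4\Lambda_s$. Hence the generators of all later steps commute with $N_s$, and $\Lambda_sN_s\lesssim H_E$ for the final dispersion relation $E$.

We stop when $\Lambda_s\le p^D$, which takes a bounded number of steps, and let $U$ be the product of the unitaries $e^S$. The last interaction has operator norm $\prec p^{D+4}L^d$. The conjugated terms $R_s$ sum to an operator between $-\frac12H_E$ and $\frac12H_E$. This proves (10). The bound on $Ua_{k\sigma}U^*$ follows from (6). The last claim holds because every leg of the generator of step $s$ carries $\chi_s$. ∎

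We now consider the dilute case, where $\kappa=p^{100}$ and $\lambda$ may be infinite. We may take the ground state to be a unit vector $\Psi$ of definite particle number. The first use of the sign of $v$ is a bound on clustering.

**Lemma 3:** *There is a constant $C$ such that, for all $n$ and all $z_1,\dots,z_n$,*
$$\|a(z_1)\cdots a(z_n)\Psi\|^2\le(C\kappa^d)^n.\tag{13}$$

<u>Proof:</u> Fix the spins. Put $A=a(z_1)\cdots a(z_n)$ and $\Phi(x)=A\Psi$, for $x\in(\mathbb Z_L^d)^n$. We have $\langle A\Psi,(H_\lambda-\mu N-\mathcal E_\lambda)A\Psi\rangle\ge0$, and removing particles does not increase $V$. With $\Delta$ the Laplacian in $x$, this gives
$$\mathrm{Re}\,\langle\Phi(x),-\Delta\Phi(x)\rangle\le n\mu\|\Phi(x)\|^2 .\tag{14}$$
The same holds for $\lambda=\infty$, since $A$ and $A^*A$ preserve the constraint.

Fix $y$ and let $\theta(x)=\prod_i\theta_i(x_i)$, with $\theta_i(x_i)=e^{-\kappa|x_i-y_i|}$. Multiply (14) by $\theta^2$ and sum by parts. The result is
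$$\langle\theta\Phi,-\Delta\,\theta\Phi\rangle\le C_1n\kappa^2\|\theta\Phi\|^2 .$$
Some variable $x_i$ therefore has kinetic energy at most $C_1\kappa^2$. So $\|\theta\Phi\|^2\le2\|\Pi_i\theta\Phi\|^2$, where $\Pi_i$ projects that variable on $\varepsilon\le2C_1\kappa^2$.

Since $\|a(f)\|=\|f\|$, the right side is at most $2\,\mathrm{tr}(\theta_i\Pi_i\theta_i)\lesssim1$ times the corresponding weighted norm without the variable $x_i$. By induction, $\|\theta\Phi\|^2\le C^n$.

By (14), $u=\|\Phi(\cdot)\|^2$ satisfies $-\Delta u\le2n\mu u$, whence $u\le e^{2n}e^{\Delta/\mu}u$. The kernel of $e^{\Delta/\mu}$ from $y$ to $x$ is at most $(C\kappa^d)^n\theta(x)^2$. This proves (13). ∎

The second use of the sign is the random walk expansion. For $n$ distinguishable particles, the kernel of $e^{-tH_\lambda}$ is an integral over independent walks $\gamma_i$ of $\prod_{i<j}(1+f_{ij})$, where
$$f_{ij}=\exp\Big(-\lambda\int_0^tv(\gamma_i-\gamma_j)\Big)-1\in[-1,0].$$
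For $\lambda=\infty$, the semigroup is extended by zero to the forbidden configurations.

We expand the product in graphs and use Penrose's inequality [17]. It states that, for $-1\le f_{ij}\le0$, the sum of $\prod f_{ij}$ over connected graphs is bounded in modulus by the sum of $\prod|f_{ij}|$ over trees.

If $\gamma_i$ makes $J_i$ jumps, at most $C(1+J_i+J_j)$ translates of $\gamma_j$ have $f_{ij}\ne0$. For $t\ge1$, the mean of $(1+J/t)^k$ is at most $C^kk!$. There are $(n-2)!/\prod(k_i-1)!$ trees with degrees $k_i$. Hence the connected part of the kernel satisfies
$$\sum_{\text{all arguments but one}}\big|(e^{-tH_\lambda})^c_n\big|\le n!\,C^nt^{n-1},\tag{15}$$
uniformly in $\lambda$. For fixed $n$, it has range $\sqrt t$ and is pointwise $\lesssim t^{-dn/2}$.

Call a state *soft* if no mode with $\varepsilon(k)>3\Lambda_0$ is occupied.

**Theorem 3:** *In the dilute case there are $\Lambda_0\asymp p^{20}$, an interaction $W$ satisfying the hypotheses of Theorem 2, and a unitary $U_0$ commuting with $N$, with $\|U_0a_{k\sigma}U_0^*-a_{k\sigma}\|\lesssim p^4$, such that the following holds for every ground state $\Psi$.*

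*The mean number of particles of $U_0\Psi$ in modes with $\varepsilon(k)>3\Lambda_0$ is $O(p^DL^d)$. Emptying these modes gives a state that minimizes $H_0-\mu N+W$ among soft states, up to $O(p^DL^d)$.*

<u>Proof:</u> Put
$$\tau=p^{-20},\quad r=\sqrt\tau,\quad\delta=p^5,\quad q=2D+3d,$$
$$c_0=\frac1{10q^2},\quad\Lambda_0=\frac{c_0}\tau,\quad\beta=\frac{bc_0}{8q^2}.$$
Let $\lambda_*=\min(\lambda,p^{-4D})$ and $H_*=H_{\lambda_*}$. In the first two steps we work with a fixed number $n$ of distinguishable particles, and constants may depend on $n$.

*Normal form of the semigroup.* Let $T=e^{-\tau H_\lambda}$ and $T_0=e^{-\tau H_0}$. Restrict one argument of $T_n^c$ to a cube of side $p^{-\epsilon}r$. By (15) and the pointwise bound, the squared Hilbert–Schmidt norm is then $\prec(\tau r^{-d})^{n-1}\le\delta^{2(n-1)}$. Distant cubes are negligibly coupled, so
$$\|T_n^c\|\prec\delta^{n-1}.$$
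This is where $d\ge3$ is needed.

Give $T^c_n$ the order $n-1$. We seek $S=\sum_{j<q}S^{(j)}$, where $S^{(j)}$ has order $j$. It will be a sum, over all subsets of between $2$ and $j+1$ particles, of translation-invariant anti-Hermitian operators of range $r$ and norm $\prec\delta^j$.

Expand $T'=e^STe^{-S}$. Each term is a product of operators acting on subsets of the particles. The terms that do not link the blocks of a given partition sum to the tensor product of $T'$ over these blocks. So the connected part of $T'$ is the sum of the terms that link all $n$ particles. For $n\ge2$, its part of order $j$ is
$$[S_n^{(j)},T_0]+X_n^{(j)},$$
where $X^{(j)}_n$ involves only lower orders of $S$. The operator $X_n^{(j)}$ is Hermitian, has range $r$ and norm $\prec\delta^j$, and vanishes for $n>j+1$.

In the eigenbasis of $T_0$, with eigenvalue $u'$ on the left and $u$ on the right, set
$$S_n^{(j)}=\frac{1-\varphi((u'-u)/\beta)}{u'-u}\,X_n^{(j)} .$$
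This is an integral of $e^{isT_0}X_n^{(j)}e^{-isT_0}$ against a rapidly decreasing function of $s$. The multiplier $e^{isT_0}$ has derivatives $\lesssim((1+|s|)r)^{|\alpha|}$. So $S^{(j)}_n$ has the required norm and range.

With this choice, the connected parts of order below $q$ change $u$ by at most $\beta$. The eigenvalues of $T_0$ lie in $[0,1]$ and multiply under tensor products. Consequently, for every fixed $n$,
$$T'=T_0+Z+Z',\qquad\|Z\|\prec\delta,\qquad\|Z'\|\prec\delta^q,\tag{16}$$
where $Z$ is Hermitian and changes $u$ by at most $q\beta$. The bound on $Z'$ is Cauchy's estimate in a parameter counting the order.

Put $\eta=1/(4dq)$ and $\ell=p^{-\eta}r$. From now on we truncate the kernels of $S$ to diameter $\ell$, which changes everything only negligibly.

Let $G\in C_c^\infty(\mathbb R)$. The $j$-th Taylor term of $G(T_0+Z)$ has norm $\lesssim\|Z\|^j$, and the remainder is bounded likewise. Its matrix elements are $\sum G[u_0,\dots,u_j]Z_{01}\cdots Z_{j-1,j}$, where $G[\cdots]$ is a divided difference [18]. Thus
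$$G(T')=G(T_0)+Z_G+Z_G',\qquad\|Z_G\|\prec\delta,\qquad\|Z_G'\|\prec\delta^q.\tag{17}$$
Here $Z_G$ changes $u$ by at most $q^2\beta$. It annihilates the eigenvectors whose eigenvalue is farther than $q^2\beta$ from the support of $G$.

*The weak interaction.* Suppose $\lambda>\lambda_*$. Then $\|T-e^{-\tau H_*}\|\lesssim\tau\lambda_*^{-3/4}$. Indeed, the two path weights agree if no interaction occurs. They differ negligibly if the interaction lasts longer than $\lambda_*^{-3/4}$. Otherwise, two consecutive jump times or endpoints are closer than $\lambda_*^{-3/4}$, which has probability $\lesssim\tau\lambda_*^{-3/4}$. Schur's test gives the claim.

So, in all cases, (17) holds for $T'_*=e^Se^{-\tau H_*}e^{-S}$ with a remainder $\prec\xi$. Here $\xi=\delta^q$ if $\lambda=\lambda_*$, and $\xi=\delta^q+p^{3D-20}$ otherwise.

Choose $G(u)=-\log u$ on $[1/8,1]$. Choose $G_1=1$ on $[0,1/8]$, with $G_1=0$ above $1/4$. Let $\Pi=\mathbf 1(T_0\ge1/2)$.

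The operator $e^SH_*e^{-S}-G(T'_*)/\tau$ has norm $\lesssim1+\lambda_*$. It is unchanged when multiplied on both sides by $G_1(T_*')$, and $\|G_1(T'_*)\Pi\|\prec\xi$ by (17). Define
$$H^{(q)}=\sum_{j<q}\frac1{j!}\,\mathrm{ad}_S^{\,j}H_* .$$
The errors just described, and the error of this truncation, are $\prec\xi+(1+\lambda_*)(\xi^2+\delta^q)\lesssim p^{2D-40}$. Therefore
$$\Pi\,(H^{(q)}-H_0)\,\Pi=\tau^{-1}\Pi Z_G\Pi+O(p^{D+1}).\tag{18}$$
The first term on the right has norm $\prec p^5\Lambda_0$. It changes $H_0$ by at most $2q^2\beta/\tau=b\Lambda_0/4$.

The operator $H^{(q)}-H_0$ is a sum of $n$-body terms of range $r$, with $2\le n\le q^2$. Multiply all their legs by $\chi(\varepsilon/3\Lambda_0)$ and call the result $\widetilde W$. On these legs the total kinetic energy is at most $6q^2\Lambda_0$, so $T_0\ge1/2$.

The $n$-body term is obtained from $H^{(q)}-H_0$ by inclusion–exclusion over subsets of the $n$ particles. So (18) applies to it. With $W=\mathcal F_{b\Lambda_0}\widetilde W$, the kernels of $W$ and $W-\widetilde W$ have $n$-body operator norms $\prec p^5\Lambda_0$ and $O(p^{D+1})$ respectively. They have range $r$, and their legs satisfy $\varepsilon\le6\Lambda_0$.

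For such a kernel $K$ we have $\|K\|_*\prec\|K\|$, up to a negligible term. To see this, note that $|K|\lesssim r^{-dn}\|K\|$ pointwise and that there are $\prec r^{d(2n-1)}$ relevant offsets in (5). Each offset gives a one-vertex network. Inserting $\chi(\varepsilon/6\Lambda_0)$ on all $2n$ legs gains $r^{-d(n-1)}$ by Lemma 2(i). The powers of $r$ cancel.

Hence $W$ satisfies the hypotheses of Theorem 2. After second quantization, we have in every soft state
$$\langle H^{(q)}\rangle=\langle H_0+W\rangle+O(p^DL^d).\tag{19}$$

*The unitary $U_0$.* We pass to Fock space. Divide the lattice into cubes $Q$ of side comparable to $\ell$. Write $S=\sum_QS_Q$, by multiplying each kernel by the fraction of its arguments that lie in $Q$. Then $S_Q$ is supported in an enlarged cube $Q^+$ and conserves the number $N_{Q^+}$ of particles there. Put $n_*=p^{-2d\eta}$ and
$$\hat S=\sum_QS_Q\,\mathbf 1(N_{Q^+}\le n_*),\qquad U_0=e^{\hat S}.$$
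Each summand has norm $\prec\delta n_*^q$, hence at most $p^4$. So for $X$ supported on boundedly many cubes, $\|\mathrm{ad}_{\hat S}^{\,j}X\|\lesssim p^{4j}\|X\|$.

We also need the following bound. If each $X_Q$ is even and supported within distance $C\ell$ of $Q$, then
$$\Big\|\Big[\sum_QX_Q,a(f)\Big]\Big\|\lesssim\max_Q\|X_Q\|\,\|f\|.\tag{20}$$
Indeed, the commutator $F$ is a sum of odd local terms, distant ones anticommute, and $\|F\|^2\le\|\{F,F^*\}\|$. In particular, $\|U_0a_{k\sigma}U_0^*-a_{k\sigma}\|\lesssim p^4$.

Consider a box of side $C\ell$. Its particle number has $j$-th factorial moment at most $(Cp^{-d\eta})^j$. This holds in $\Psi$ by Lemma 3, and in a soft state because $a(z)$ then acts as an operator of norm $\lesssim r^{-d/2}$. The box therefore holds more than $n_*$ particles with negligible probability. On these states, $\hat S$ may be replaced by $S$ in any fixed commutator with a local polynomial that does not raise the particle number.

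Let $\hat H=\sum_{j<q}\mathrm{ad}_{\hat S}^{\,j}H_*/j!$. Then
$$\|U_0H_*U_0^*-\hat H\|\lesssim(1+\lambda_*)p^{4q}L^d .$$
Together with (19), this gives in every soft state
$$\langle U_0H_*U_0^*\rangle=\langle H_0+W\rangle+O(p^DL^d).\tag{21}$$

*Absence of fast particles.* Let $f=(1-\chi(\varepsilon/\Lambda_0))\delta_z$ for a site and spin $z$. Truncating $f$ at distance $\ell$ from $z$ is a negligible change. With the truncated $f$, put
$$A=\sum_{j<q}\frac{(-1)^j}{j!}\,\mathrm{ad}_S^{\,j}\,a(f).$$
By the preceding step, $\|a(f)U_0\Psi\|\le\|A\Psi\|+O(p^{4q})$.

Let $t=p^{-30}$. We claim that on each fixed $n$-particle sector
$$\|Ae^{-tH_\lambda}\|\prec\delta^q.\tag{22}$$
There $A$ differs from $e^{-S}a(f)e^S$ by $\prec\delta^q$, and $a(f)=a(f)\mathbf 1(T_0\le e^{-c_0})$. Choose $G_2=1$ on $[e^{-c_0/4},1]$, with $G_2=0$ below $e^{-c_0/2}$. Then $(T')^{t/\tau}(1-G_2(T'))$ is negligible. By (17), $\|\mathbf 1(T_0\le e^{-c_0})G_2(T')\|\prec\delta^q$. This proves (22).

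To carry (22) over to $\Psi$, consider a normal-ordered monomial of $A$ with $m$ annihilators, acting on $e^{-tH_\lambda}$. Regard the $m$ walks that end at its annihilators as one root vertex of the graph expansion. Separate the $j$ further walks connected to the root from all the others. The others resum to $e^{-tH_\lambda}$. The choice of the $j$ walks is accounted for by $j$ creators and $j$ annihilators with a factor $1/j!$. We obtain the exact finite sum
$$Ae^{-tH_\lambda}=\sum_{n\ge1}\ \sum_{z',z}B_n(z';z)\,a^*(z'_1)\cdots a^*(z'_{n-1})\,e^{-tH_\lambda}\,a(z_n)\cdots a(z_1).\tag{23}$$

Penrose's inequality still applies, since the merged root has weights $\prod_{l\le m}(1+f_{li})-1\in[-1,0]$. The proof of (15) then gives
$$\|B_n\|_1\le\|A\|_1(Ct)^n,$$
where $\|\cdot\|_1$ is the sum of the moduli of the coefficients. Here $\|A\|_1\le p^{-C}$, and $C$ does not depend on $n$. We may take $B_n$ antisymmetric.

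Apply (23) to $\Psi$. We have $H_\lambda-\mu N\ge\mathcal E_\lambda$ in every sector, with equality on $\Psi$. Together with Lemma 3 and $t\mu\le1$, this gives
$$\|A\Psi\|\le\sum_n\|B_n\|_1\,e^{nt\mu}(C\kappa^d)^{n/2}\le\sum_n\|B_n\|_1\,(Cp^{50d})^n.\tag{24}$$
Since $tp^{50d}\le p^{120}$, the terms with $n$ above a fixed $n_0$ contribute $O(p^{4q})$.

For $n\le n_0$, restrict (23) to the $n$-particle sector. It expresses $B_n$ through $Ae^{-tH_\lambda}$ and $B_1,\dots,B_{n-1}$. By (22) and induction, every coefficient of $B_n$ is $\prec\delta^q$.

The polynomial $A$ is supported within $C\ell$ of $z$, and the walks travel distances of order $p^{-15}$. So coefficients with an argument farther than $p^{-20}$ from $z$ have a negligible sum. There are $\lesssim p^{-40dn}$ others, and this is outweighed by $p^{50dn}$ in (24).

Thus $\|a(f)U_0\Psi\|\lesssim p^{4q}$. Let $n'_\sigma(k)$ be the occupation numbers of $U_0\Psi$. Squaring and summing over $z$ gives
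$$\sum_{\varepsilon(k)>3\Lambda_0,\ \sigma}n'_\sigma(k)\lesssim p^{8q}L^d.\tag{25}$$

*Comparison of energies.* We empty the modes in (25) one at a time. For one mode $a$, with $\hat n=a^*a$, the corresponding channel changes an observable $X$ by
$$a^*[X,a]-(1-\hat n)[X,\hat n]\hat n .$$
The expectation of this change is at most $3\|[X,a]\|\langle\hat n\rangle^{1/2}$. The other occupation numbers are unchanged.

By (20), $\|[\hat H,a]\|\lesssim(1+\lambda_*)\ell^d$. By (25) and the Schwarz inequality, the total change of $\langle\hat H-\mu N\rangle$ is $\lesssim(1+\lambda_*)\ell^dp^{4q}L^d=O(p^DL^d)$.

Since $H_*\le H_\lambda$ as quadratic forms, (21) shows that the emptied state has
$$\langle H_0-\mu N+W\rangle\le\mathcal E_\lambda+O(p^DL^d).$$
Also by (21), every soft state has $\langle H_0-\mu N+W\rangle\ge\mathcal E_{\lambda_*}-O(p^DL^d)$.

It remains to compare $\mathcal E_\lambda$ and $\mathcal E_{\lambda_*}$ when $\lambda>\lambda_*$. A ground state of $H_*-\mu N$ has $\langle V\rangle\lesssim L^d/\lambda_*$. Measure which sites hold a particle that contributes to $V$, and empty those sites. The resulting state has $V=0$.

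Each local term of $H_0-\mu N$ changes by at most a constant times the square root of the probability that such a site lies nearby. Therefore
$$\mathcal E_\lambda\le\mathcal E_\infty\le\mathcal E_{\lambda_*}+C\lambda_*^{-1/2}L^d ,$$
and $\lambda_*^{-1/2}=p^{2D}$. ∎

We can now prove Luttinger's theorem.

<u>Proof of Theorem 1:</u> In the dilute case, take $W$, $\Lambda_0$ and $U_0$ from Theorem 3. In the weak case, take $W=\lambda V$, $U_0=1$ and $\Lambda_0=8d/b$. Then every state is soft, Theorem 2 applies by (5), and the conclusions of Theorem 3 are trivial.

Let $E$ and $U$ be given by Theorem 2. They do not depend on the ground state, and (8) gives the stated bounds on $E$.

Apply $U^*$ to the filled sea $\{E<0\}$. The resulting state is soft, and by (10) its energy is at most $e+p^DL^d$. Now take a ground state, apply $U_0$, empty the modes with $\varepsilon>3\Lambda_0$, and apply $U$. By Theorem 3 and the lower bound in (10), the final state satisfies
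$$\langle H_E\rangle\lesssim p^DL^d .$$

Near $\{E=0\}$ we have $|\nabla E|\asymp\kappa$, on a region of diameter $\lesssim\kappa$. So there are $O(p^{D/2}L^d)$ modes with $|E|\le p^{D/2}$. Every excitation in another mode costs at least $p^{D/2}$. The final state therefore has $O(p^{D/2}L^d)$ particles and holes in total.

Both unitaries conserve $N$, and the emptying removes $O(p^DL^d)$ particles. The sea contains $(2\,\mathrm{Vol}\{E<0\}+O(1/L))L^d$ modes. This gives (4) with an error $O(p^{D/2})$.

By Chebyshev's inequality, all but $O(p^{D/2-6}L^d)$ modes have excitation probability at most $p^6$, both in the final state and in the state just before the last unitary if we count only what the emptying removes. Undoing $U$ and $U_0$ changes each of $\langle a^*_{k\sigma}a_{k\sigma}\rangle^{1/2}$ and $\langle a_{k\sigma}a^*_{k\sigma}\rangle^{1/2}$ by $\prec p^3$. For these modes, the left side of (3) is thus $\prec p^6$, and hence at most $p^5\le g^{1/60}$.

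Finally, $p^{D/2-6}\le p\,g^M$, which absorbs the constants. ∎

The set $\{E=0\}$ is a smooth surface, and by (3) it is the interacting Fermi surface. A free gas of the same density has Fermi volume $\rho/2$. So (4) says that the interaction changes the Fermi volume by at most $g^M$. The statement can be made without reference to $E$:
$$L^{-d}\,\#\{(k,\sigma):\ n_\sigma(k)>\tfrac12\}=\rho+O(g^M).$$
For $\lambda\ge1$ we have $g\asymp\rho^{1/d}$, so the error is smaller than every power of the density. At fixed $\mu$ it is smaller than every power of $\lambda$. For the model (1), the formal identity of [4] thus becomes an estimate on actual ground states.

The case $\lambda=\infty$ also applies to the Kondo lattice, for which the large Fermi surface was derived in [3] under a Fermi liquid hypothesis. Take $L$ even, infinite antiferromagnetic exchange, and $n_c\le1$ conduction electrons per site. Each site then holds either a singlet or a bare local moment.

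Following Lacroix [19], regard the bare moments as particles. The projected conduction electron annihilator becomes $\pm2^{-1/2}a^*_{x,-\sigma}$. After the sign change $a_x\mapsto(-1)^{x_1+\dots+x_d}a_x$, the projected nearest-neighbour hopping is, up to a factor and a shift of the chemical potential, the Hubbard Hamiltonian $H_\infty$ at density $\rho=1-n_c$.

Let $\boldsymbol\pi=(\pi,\dots,\pi)$, and let $\rho_\sigma$ be the density of bare moments of spin $\sigma$. Computing the diagonal and off-diagonal terms separately, one finds the conduction electron occupation number
$$n^c_\sigma(k)=\tfrac12\big(1-\rho_\sigma-n_{-\sigma}(\boldsymbol\pi-k)\big).$$
By Theorem 1, near half filling it falls from almost $\frac12$ to almost $0$ across the surface $\{E(\boldsymbol\pi-k)=0\}$. The volume $\mathcal V$ on the occupied side satisfies
$$2\mathcal V=1+n_c+O\big((1-n_c)^M\big)$$
for every $M$. The local moments are counted in the Fermi volume.

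Our result does not give an exact discontinuity. None is expected here, since the Kohn–Luttinger mechanism [20] should round the Fermi surface on a scale beyond all orders in $g$. The fractional exponents in Theorem 1 have not been optimized. Strong repulsion in two dimensions, where the effective coupling is only logarithmically small, and strong repulsion at densities of order one are not covered.
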